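# Confidence intervals in sparse regression with unknown covariance: the full minimax phase diagram

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to factors $n^{o(1)}$, the minimax length of confidence intervals for a linear functional $\xi^\top\beta$ in $k$-sparse Gaussian regression with unknown design covariance. The result covers every loading $\xi$, every sparsity $k=n^a$ with $0\le a\le1$, and every limit of $p/n$. It settles the intermediate-loading problem of Cai and Guo and removes their restriction $k<\sqrt p$. When $p/n$ has a finite limit above one, the root-$n$ rate fails beyond $k=\sqrt n$, and the debiased Lasso rate $k/n$ is optimal only up to a second transition. For $p=O(n)$ we also determine the cost of adapting to unknown sparsity. Beyond the second transition, honest adaptive intervals exist.

## 1. Problem and results

We observe $X\in\mathbb R^{n\times p}$ with independent $N(0,\Sigma)$ rows $x_i$, and $y=X\beta+\varepsilon$, where $\varepsilon\sim N(0,\sigma^2I)$ is independent of $X$. Fix $\kappa>1$ and $0<\alpha<1/2$, and put
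$$\Theta(k)=\{(\beta,\Sigma,\sigma):\ \|\beta\|_0\le k,\ \ \kappa^{-1}I\preceq\Sigma\preceq I,\ \ 0<\sigma\le1\}.$$
Up to scaling, this is the class of Cai and Guo [4]. For $k_1\le k$, their adaptation benchmark is
$$L(k_1,k;\xi)=\inf_{\rm CI}\ \sup_{\Theta(k_1)}\mathbb E\,|{\rm CI}|.$$
The infimum is over intervals that cover $\xi^\top\beta$ with probability at least $1-\alpha$ throughout $\Theta(k)$. The minimax length is $L(k;\xi)=L(k,k;\xi)$.

We write $\|\cdot\|$ for the Euclidean and operator norms. We write $\|\xi\|_{(m)}$ for the Euclidean norm of the $m\wedge p$ entries of $\xi$ that are largest in absolute value.

### 1.1 Previous results

- The debiased Lasso [9, 16, 18] estimates one coefficient at rate $n^{-1/2}+k\log p/n$. Better rates are available when $\Sigma$ is known or $\Sigma^{-1}$ is sparse [3, 10].
- Cai and Guo [4] proved this rate optimal when $k\lesssim p^{c}$ with $c<1/2$. They treated loadings with $q$ comparable nonzero entries, for $q\lesssim k$ and for $q$ polynomially larger than $k^2$. They posed the intermediate range as an open problem. For one coefficient, they showed that adaptation is impossible outside the parametric range.
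- Xie and Huang [17] treated arbitrary loadings, again for $k\lesssim p^c$ with $c<1/2$. Their bounds match up to logarithms when $k\lesssim\sqrt n/\log p$. For larger $k$, ignoring logarithms, their upper bound is $\|\xi\|_{(n)}k/n$ and their lower bound is $\|\xi\|_{(k^2)}/\sqrt n+\|\xi\|_{(k)}k/n$. They supported the upper bound with a computational (low-degree) lower bound and left its statistical optimality open.
- Lu [12] solved the problem without sparsity, for bounded $\|\beta\|$ and $p/n\to\delta\in(1,\infty)$. The minimax mean squared error has order $n^{-\omega}$, with $\omega$ as defined below. Earlier moment methods appear in [6, 11].

When $p\asymp n$, the sparse lower bounds above give nothing beyond $n^{-1/2}$ for a coefficient. To my knowledge, the whole range $\sqrt n\ll k\ll n$ was open there.

### 1.2 The theorem

Throughout, $n\to\infty$, $1\le k_1\le k\le p$, and
$$p/n\to\delta\in[0,\infty],\qquad \log p\le n^{o(1)},\qquad k=n^{a+o(1)},\qquad k_1=n^{a_1+o(1)},\qquad a\le1 .$$
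When $a=1$, and only then, we add the constraint $\|\beta\|\le1$ to both classes.

For $1<\delta<\infty$, let $\omega=\omega(\delta,\kappa)$ be the probability that planar Brownian motion started at $1$ reaches the circle $|w|=\sqrt\delta$ before the segment $[0,1-1/\kappa]$. This harmonic measure is Lu's exponent. Put $\omega=1$ if $\delta\le1$ and $\omega=0$ if $\delta=\infty$.

**Theorem 1.** *The following hold uniformly over $\xi\ne0$.*

*(a) The minimax length is*
$$L(k;\xi)=n^{o(1)}\ \frac{\|\xi\|_{(k^2\wedge n)}}{\sqrt n}\ \min\Big\{1+\frac{k}{\sqrt n},\ k^{(1-\omega)/2}\Big\}.$$

*(b) Let $s=\min\{k,k_1+\sqrt n\}$. Then*
$$L(k_1,k;\xi)\ \ge\ n^{-o(1)}\ \frac{\|\xi\|_{(k^2\wedge n)}}{\sqrt n}\ \min\Big\{1+\sqrt{\frac{ks}{n}},\ s^{(1-\omega)/2}\Big\}.\tag{1}$$
*This bound is attained up to $n^{o(1)}$, by an interval that does not depend on $k_1$, whenever*
$$\min\{k,\sqrt p\}\le n^{o(1)}(k_1+\sqrt n).\tag{2}$$

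Condition (2) holds if $k_1=k$, so (a) follows from (b). It also holds if $p=O(n)$, if $k\le\sqrt n$, or if $k_1\ge\sqrt p$.

The theorem has three main consequences.

**Three phases for one coefficient.** For every $\delta>1$:

| Sparsity | $L(k;e_1)$ up to $n^{o(1)}$ | Attained by |
|---|---|---|
| $k\le n^{1/2}$ | $n^{-1/2}$ | debiased Lasso |
| $n^{1/2}\le k\le n^{1/(1+\omega)}$ | $k/n$ | debiased Lasso |
| $n^{1/(1+\omega)}\le k\le n$ | $k^{(1-\omega)/2}/\sqrt n$ | Lasso with a moment correction |

The $\sqrt n$ sparsity barrier is therefore already present at $p=1.01n$. For $p=2n$ and $\kappa=4$ we have $\omega\approx0.63$, and the second transition is near $k=n^{0.61}$.

**All loadings.** If $p/n\to\infty$, then
$$L(k;\xi)=n^{o(1)}\,(n^{-1/2}+k/n)\,\|\xi\|_{(k^2\wedge n)}.$$
This settles the open problem of [4] to polynomial order. It also shows that, for the minimax length, the barrier in [17] is information-theoretic. For example, take $k=n^{2/3}$, $p=n^2$, and a sum of $n$ coefficients. The previous bounds were $n^{o(1)}$ and $n^{1/6+o(1)}$, and the second is the truth.

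**Adaptation.** Let $1<\delta<\infty$, $\xi=e_1$ and $a_1<a$. Comparing exponents gives
$$L(k_1,k;e_1)=n^{o(1)}L(k_1;e_1)\quad\Longleftrightarrow\quad a\le\tfrac12\ \ \text{ or }\ \ a_1\ge\tfrac1{1+\omega}.$$
In particular, a single interval is valid for all $\|\beta\|\le1$ and has minimax length, up to $n^{o(1)}$, at every sparsity in the third phase.

The main new argument is the lower bound. It uses a prior on $\Sigma$ under which a nuisance parameter behaves as if it had been chosen after seeing the design (Section 3). It combines this with sparse priors that imitate a correlation between two Gaussian noise vectors (Section 4).

### 1.3 Conventions and a formula for $\omega$

"With high probability" (whp) means with probability $1-o(1)$. Constants $C$ do not depend on $n$ or $\xi$.

For $1<\delta<\infty$, put
$$x_\pm=(1\pm\delta^{-1/2})^2,\qquad E=[x_-,x_+],\qquad \lambda=\lambda(\delta,\kappa)=\frac1{\kappa-1}-\frac1{\delta\kappa}>0 .$$
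The Joukowski map
$$w\mapsto(1-w/\delta)(1-1/w)\tag{3}$$
takes the disc $|w|<\sqrt\delta$ conformally onto $\widehat{\mathbb C}\setminus E$. It sends $[0,1-1/\kappa]$ to $[-\infty,-\lambda]$ and $1$ to $0$. The Schwarz–Christoffel map of the upper half-plane onto a rectangle then gives
$$\omega=\frac{\mathcal I(0)}{\mathcal I(x_-)},\qquad \mathcal I(x)=\int_{-\lambda}^x\frac{dt}{\sqrt{(t+\lambda)(x_--t)(x_+-t)}} .$$
So $\omega$ lies in $(0,1)$ and is continuous in $(\delta,\kappa)$. It tends to $1$ as $\delta\downarrow1$ and to $0$ as $\delta\to\infty$.

## 2. The upper bound

In this section $\ell$ denotes a sufficiently large deterministic factor of size $n^{o(1)}$, which may change from line to line. Probability statements are uniform over the indicated class. We assume (2).

### 2.1 A pilot estimator with a certified error

Set aside three subsamples of size $n_0=\lfloor n/\log n\rfloor$. On the first, compute the Lasso with penalty $C\sqrt{\log(np)/n_0}$. If $\beta$ is $j$-sparse and $j\log(np)=o(n_0)$, its squared error is at most $Cj\log(np)/n_0$ with probability $1-O(1/n)$ [2, 15].

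Let $\hat\beta$ be a nearest point to the Lasso among the coefficient vectors allowed in $\Theta(k)$. This at most doubles the error. Put $v=\beta-\hat\beta$, so that $\|v\|_1\le\sqrt{2k}\,\|v\|$. For $j\in\{k_1,k\}$,
$$\|v\|^2\le\min\{4,\ \ell j/n\}\quad\text{with probability }1-O(1/n)\text{ on }\Theta(j).$$
When $j=n^{1+o(1)}$, this follows from the norm constraint.

As in [13], we now estimate the error. Let $\hat q$ and $\hat q'$ be the averages of $x_i(y_i-x_i^\top\hat\beta)$ over the other two subsamples. Given $v$ with $\|v\|\le2$, they are independent, with mean $q=\Sigma v$ and covariance at most $CI/n_0$. Hence $\hat q^\top\hat q'$ has mean $\|q\|^2\ge\|v\|^2/\kappa^2$ and variance at most $C(\|q\|^2/n_0+p/n_0^2)$. Define
$$B^2=\min\big\{\ell k/n,\ \ 2\kappa^2|\hat q^\top\hat q'|+\ell\sqrt p/n\big\}.$$
Chebyshev's inequality and (2) give
$$\|v\|\le B\ \text{ whp on }\Theta(k),\qquad \mathbb EB^2\le\frac{\ell\min\{k,k_1+\sqrt p\}}n\le\frac{\ell s}n\ \text{ on }\Theta(k_1).\tag{4}$$

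### 2.2 Debiasing

Let $u$ be a unit vector and $\hat\Sigma=X^\top X/n$. Following [4, 9], choose $\hat w$, as a function of $X$, such that
$$\hat w^\top\hat\Sigma\hat w\le2\kappa,\qquad \|\hat\Sigma\hat w-u\|_\infty\le C\sqrt{\log(np)/n}.$$
By Bernstein's inequality, $\Sigma^{-1}u$ is feasible whp. The estimator $u^\top\hat\beta+\hat w^\top X^\top(y-X\hat\beta)/n$ of $u^\top\beta$ has error $\hat w^\top X^\top\varepsilon/n+(\hat\Sigma\hat w-u)^\top v$. Whp this is at most
$$\ell\big(n^{-1/2}+B\sqrt{k/n}\big)\tag{5}$$
in absolute value.

For a general loading we split $\xi$ as in [17]. Let $T$ index its $m=k^2\wedge n$ largest entries. Apply (5) to $\xi_T$, and use the plug-in estimator for the rest. The plug-in error is at most
$$\|\xi_{T^c}\|_\infty\|v\|_1\le\|\xi\|_{(m)}\sqrt{2k/m}\,B\le\ell\,\|\xi\|_{(m)}\big(n^{-1/2}+B\sqrt{k/n}\big).$$
By (4), the resulting interval has expected length at most $\ell\|\xi\|_{(m)}n^{-1/2}(1+\sqrt{ks/n})$ on $\Theta(k_1)$.

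This attains (1) if $a\le1/2$ or $\delta=\infty$. Otherwise $\|\xi\|_{(m)}\asymp\|\xi\|$, and it remains to attain $s^{(1-\omega)/2}/\sqrt n$ for a unit vector $u$. We then report the shorter of the two intervals.

### 2.3 A moment correction

We use U-statistics in the spirit of [6, 11], with a variance bound that has the sharp exponential growth rate. Write $\Delta=I-\Sigma$ and $(N)_l=N(N-1)\cdots(N-l+1)$.

**Lemma 2.** *Let $u,q$ be fixed vectors, $P\ge\max(p,N)$ and $16l^2\le N$. The statistic*
$$U_l(q)=\frac1{(N)_l}\sum_{i_1,\dots,i_l\le N\ \rm distinct}u^\top(I-x_{i_1}x_{i_1}^\top)\cdots(I-x_{i_l}x_{i_l}^\top)\,q$$
*has mean $u^\top\Delta^lq$ and variance at most $16\kappa^2\,l\,\|u\|^2\|q\|^2(P/N)^l/N$.*

*Proof.* Take $u,q$ to be unit vectors. Write $I-x_ix_i^\top=\Delta+E_i$ with $\mathbb EE_i=0$, and put $G=(I-z\Delta)^{-1}$ for complex $|z|\le1$. Expanding the product gives
$$U_l-u^\top\Delta^lq=\sum_{j=1}^l[z^{l-j}]\,T_j(z),\qquad T_j(z)=\frac1{(N)_j}\sum_{\rm distinct}u^\top GE_{i_1}G\cdots E_{i_j}Gq,$$
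where $[z^r]$ extracts a Taylor coefficient. Terms with different $j$ are orthogonal.

For $0\le t<1$ we have $|1-zt|\ge1-t$. Hence $M=\Sigma^{1/2}G\Sigma^{1/2}$ has norm at most $1$, and $\|\Sigma^{1/2}G\|\le\sqrt\kappa$.

In $\mathbb E|T_j|^2$, only pairs of tuples that are permutations of each other contribute. For standard Gaussian $g$,
$$\mathbb E(g_ag_b-\delta_{ab})(g_cg_d-\delta_{cd})=\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}.$$
So $(N)_j\,\mathbb E|T_j|^2$ is a sum of contractions of two chains, indexed by a permutation and an orientation of each factor. Each contraction consists of two paths and some cycles. The paths together contribute at most $\kappa^2$. Each cycle is the trace of an alternating product of $M$ and $\bar M$, and contributes at most $P$.

The first chain has $j-1$ links $M$. Suppose exactly $r$ of them do not lie on a cycle of length two. Then there are at most $j-1-r/2$ cycles. These $r$ links cut the chain into $r+1$ blocks, and the order and orientations of the blocks determine the contraction. There are therefore at most $\binom{j-1}r(r+1)!\,2^{r+1}\le2(r+1)(2j)^r$ such contractions. Since $2j/\sqrt P\le1/2$ and $(N)_j\ge N^j/2$,
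$$\mathbb E|T_j|^2\le\frac{\kappa^2P^{j-1}}{(N)_j}\sum_{r\ge0}2(r+1)\Big(\frac{2j}{\sqrt P}\Big)^r\le\frac{16\kappa^2}P\Big(\frac PN\Big)^j .$$
Apply Cauchy's formula on $|z|=\sqrt{N/P}$ and sum over $j$. ∎

Let $\nu$ be the signed measure on $[0,1-1/\kappa]$ defined by $\int\phi\,d\nu=u^\top\phi(\Delta)\Sigma v$. Its total variation norm is at most $\|v\|$, and
$$u^\top\beta=u^\top\hat\beta+\int\frac{d\nu(t)}{1-t}.\tag{6}$$
Fix $\delta'>\max(\delta,1)$. Apply Lemma 2 to the remaining $N=n-3n_0$ rows, with $P=\delta'N$, conditionally on $\hat q$. Given $v$ with $\|v\|\le2$, we have $\mathbb E\|\hat q\|^2\le C\log n$ and ${\rm Var}(u^\top\Delta^l\hat q)\le C/n_0$. Chebyshev's inequality and a union bound give, whp,
$$\Big|U_l(\hat q)-\int t^l\,d\nu\Big|\le\ell\,\delta'^{\,l/2}n^{-1/2}\qquad(0\le l\le\log^2n).\tag{7}$$

Our interval is the range of (6) over all signed measures on $[0,1-1/\kappa]$ that have norm at most $B$ and satisfy (7). If there is no such measure, we report a point. The interval covers $u^\top\beta$ whp.

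We bound its length by the two-constants theorem [14, Theorem 4.3.7], which Lu [12] used for the dense problem. For two feasible measures, put $F(w)=\int(w-t)^{-1}d(\nu_1-\nu_2)(t)$. Its Laurent series and (7) give $|F|\le\ell n^{-1/2}$ on $|w|=\sqrt{\delta'}$. Here the terms beyond $\log^2n$ contribute only $O(B(1-1/\kappa)^{\log^2n})$.

Let $\mathsf h$ be the harmonic function on the slit disc with boundary values $1$ on the circle and $0$ on the segment. For small $\eta>0$, the curve $\{\mathsf h=\eta\}$ stays away from the segment, so $|F|\le C_\eta B$ there. The maximum principle for $\log|F|$ on $\{\mathsf h>\eta\}$ gives
$$|F(1)|\le\ell\,B^{1-\omega_1}n^{-\omega_1/2},\qquad\omega_1=\frac{\omega(\delta',\kappa)-\eta}{1-\eta}.$$
By (4) and Jensen's inequality, the expected length on $\Theta(k_1)$ is at most $\ell s^{(1-\omega_1)/2}/\sqrt n$. We can take $\omega_1$ arbitrarily close to $\omega$. This proves the upper bound.

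## 3. A prior that sees the design

A prior cannot depend on the observed design. We show that it can imitate such dependence through the unknown covariance.

In this section $d/n\to\delta\in(1,\infty)$, $\kappa'>1$, $\omega'=\omega(\delta,\kappa')$ and $\lambda=\lambda(\delta,\kappa')$. Fix $r_1,r_2>0$ with
$$r_1+r_2<1,\qquad\omega'r_2<(1-\omega')r_1.\tag{8}$$
Put $R=\lfloor n/\log n\rfloor$ and $u_i=i/(\lambda R)$ for $1\le i\le R$.

**Lemma 3.** *There is a compact interval $E'\subset(0,5)$, containing $E$ in its interior, such that for large $n$ there are real $c_1,\dots,c_R$ with*
$$\sum_ic_i=1,\qquad|c_i|\le\frac{n^{r_1}}R,\qquad\sup_{x\in E'}\Big|\sum_i\frac{c_i}{1+u_ix}\Big|\le n^{-r_2}.$$

*Proof.* Let $\tilde E=\{-1/x:x\in E\}$. Let $\Phi$ map $\widehat{\mathbb C}\setminus([0,1/\lambda]\cup\tilde E)$ conformally onto an annulus $1<|\Phi|<e^\mu$, with $[0,1/\lambda]$ corresponding to the inner circle. Composing (3) with $x\mapsto-1/x$ shows that $|\Phi(\infty)|=e^{\mu\omega'}$.

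By (8), we can choose $T,\epsilon>0$ with $T\omega'<r_1$ and $T(1-\omega'-\epsilon)>r_2$. Fix $z_0\in\tilde E$ and put
$$\psi(z)=\frac1{z-z_0}\Big(\frac{\Phi(\infty)}{\Phi(z)}\Big)^{\lfloor T\log n/\mu\rfloor}.$$
Fix a contour $\Gamma_1$ around $\tilde E$, close enough that $|\Phi|\ge e^{\mu(1-\epsilon)}$ on it. Choose $E'$ so that $-1/x$ lies inside $\Gamma_1$ for all $x\in E'$. Then $|\psi|=o(n^{-r_2})$ on $\Gamma_1$, and $|\psi|=o(n^{r_1})$ uniformly near $[0,1/\lambda]$.

Let $\Gamma_0$ be a small contour around $[0,1/\lambda]$. Since $\psi(z)\sim1/z$ at infinity,
$$\frac1{2\pi i}\oint_{\Gamma_0\cup\Gamma_1}\psi(z)\,dz=1,\qquad\oint_{\Gamma_0\cup\Gamma_1}\frac{\psi(z)}{1+zx}\,dz=0\quad(x\in E').$$
Collapse $\Gamma_0$ onto the segment, using Fatou's theorem and bounded convergence, and take real parts. This gives a real function $\phi$ on $[0,1/\lambda]$ with
$$\|\phi\|_\infty=o(n^{r_1}),\qquad\int\phi=1+o(1),\qquad\sup_{x\in E'}\Big|\int\frac{\phi(u)\,du}{1+ux}\Big|=o(n^{-r_2}).$$
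Set $c_i=\int_{u_{i-1}}^{u_i}\phi\big/\int\phi$, with $u_0=0$. The discretization error is $O(n^{r_1}/R)=o(n^{-r_2})$. ∎

**The construction.** Put $w_i=c_iu_i$ and
$$f(x)=\sum_i\frac{w_i}{1+u_ix},\qquad\text{so that}\qquad1-xf(x)=\sum_i\frac{c_i}{1+u_ix}.$$
Draw $z_1,\dots,z_R\in\mathbb R^d$ from the density proportional to
$$(\det\Omega)^{-n/2}\exp\Big(-\tfrac12\sum_i\|z_i\|^2\Big),\qquad\Omega=I+\frac1d\sum_iu_iz_iz_i^\top .$$
Given these vectors, let $W\in\mathbb R^{n\times d}$ have independent $N(0,\Omega^{-1})$ rows. Put $K=WW^\top/d$.

Fix $\eta>0$ and put $H=n^{-r_1-\eta}$. For $\|h\|\le H$, draw $h_1,\dots,h_R$ uniformly from $\{x:\|x\|=H,\ x-h\perp h\}$, independently of each other and of everything else. Then $\mathbb Eh_i=h$. Define
$$\gamma_h=\sum_iw_i\,z_iz_i^\top h_i .$$
This vector is built without reference to $W$, and the law of $W$ does not depend on $h$.

**Proposition 4.** *The following hold uniformly over $\|h\|\le H$.*

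1. *We have $I\preceq\Omega\preceq(\kappa'+o_P(1))I$. Whp, $\|K\|\le5$, $\|f(K)\|\le C$ and $\|I-Kf(K)\|\le n^{-r_2}$.*
2. *For large $n$, $\mathbb E\|\gamma_h\|^2\le n^{-\eta}$. The law of $\gamma_h$ is invariant under orthogonal maps fixing $h$.*
3. *Let $e'\sim N(0,I_n/2)$ be independent of everything else. There is a matrix $V(W)\succeq0$, not depending on $h$, such that*
$$\mathbb E\ {\rm TV}\Big({\rm Law}(W\gamma_h+e'\mid W),\ N\big(f(K)Wh,\ V(W)+I/2\big)\Big)\to0 .$$

*Proof.* The determinant in the prior cancels the one in the likelihood of $W$. Therefore, **given $W$, the $z_i$ are independent Gaussians**:
$$z_i\sim N(0,Q_i),\qquad Q_i=(I+u_iW^\top W/d)^{-1}\preceq I.\tag{9}$$
The joint law of $(z_1,\dots,z_R,W)$ is invariant under orthogonal maps of $\mathbb R^d$.

*Part 1.* Write $W=G\Omega^{-1/2}$, with $G$ standard Gaussian and independent of $\Omega$. Let $\Pi$ project onto a $(d-R)$-dimensional subspace orthogonal to all the $z_i$. Then
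$$G\Pi G^\top\preceq WW^\top\preceq GG^\top .$$
Both bounds are white Wishart matrices, and $R=o(d)$. By the Bai–Yin theorem [1], the spectrum of $K$ lies in $E'$ whp. Lemma 3 now gives the three claims about $K$.

By the same sandwich and the Marchenko–Pastur theorem [1], the trace of $C_*=(d\lambda I+W^\top W)^{-1}$ converges in probability to the unique positive root $m$ of
$$\frac1m=\lambda+\frac1{\delta(1+m)}.$$
By the definition of $\lambda$, this root is $\kappa'-1$.

Let $Z$ have columns $\sqrt{u_i/d}\,z_i$, so that $\Omega=I+ZZ^\top$. Given $W$, these columns are independent centered Gaussians with covariances at most $C_*$. For a standard Gaussian $d\times R$ matrix $G'$, Jensen's inequality and the Chevet–Gordon bound [7, Proposition 10.1] give
$$\mathbb E[\|Z\|\mid W]\le\mathbb E[\|C_*^{1/2}G'\|\mid W]\le\sqrt{{\rm tr}\,C_*}+\sqrt{R\|C_*\|}.$$
Also ${\rm Var}(\|Z\|\mid W)\le\|C_*\|\le1/(d\lambda)$ by the Gaussian Poincaré inequality. Hence $\|Z\|^2\le\kappa'-1+o_P(1)$.

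*Part 2.* Put $A=n^{r_1}/\lambda$. Then $|w_i|\le A/R$ and $AH=O(n^{-\eta})$. Given $W$, the summands of $\gamma_h$ are independent with means $w_iQ_ih$, and $\mathbb E\|z_i\|^2(z_i^\top h_i)^2\le3dH^2$. Thus
$$\mathbb E\|\gamma_h\|^2\le A^2H^2(1+3d/R)=O(n^{-2\eta}\log n).$$
The invariance follows from the construction.

*Part 3.* Put $T_i=z_i^\top h_i$ and $v_i=h_i^\top Q_ih_i\le H^2$. Given $W$ and all $(h_i,T_i)$, the vector $\gamma_h$ is Gaussian with mean and covariance
$$m_h=\sum_iw_iQ_ih_i\frac{T_i^2}{v_i},\qquad S_h=\sum_iw_i^2T_i^2\Big(Q_i-\frac{Q_ih_ih_i^\top Q_i}{v_i}\Big).$$
We compare these with
$$\bar m=\sum_iw_iQ_ih,\qquad\bar S=H^2\sum_iw_i^2\,\frac{{\rm tr}\,Q_i}d\,Q_i .$$
Note that $W\bar m=f(K)Wh$, and that $V(W)=W\bar SW^\top$ does not depend on $h$.

Given $W$ and the $h_i$, the ratios $T_i^2/v_i$ are independent $\chi^2_1$ variables. Hence $\mathbb E\|m_h-\bar m\|^2\le3A^2H^2/R$. Next,
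$$S_h-\bar S=\sum_iw_i^2(T_i^2-v_i)Q_i+\sum_iw_i^2\Big(v_i-\frac{H^2{\rm tr}\,Q_i}d\Big)Q_i-\sum_iw_i^2T_i^2\frac{Q_ih_ih_i^\top Q_i}{v_i}.$$
We bound the expected Frobenius norm of each sum, using $\|Q_i\|_F\le\sqrt d$.

- The first has conditionally independent centered terms. It contributes at most $A^2H^2\sqrt{2d/R^3}$.
- The law of $W$ is orthogonally invariant, and $h_i$ is independent of $W$. The variance formula for a quadratic form on the sphere gives $\mathbb E(v_i-H^2{\rm tr}\,Q_i/d)^2\le2H^4/d$. The second sum contributes at most $\sqrt2A^2H^2/R$.
- Each rank-one fraction has norm at most $1$. The third sum contributes at most $A^2H^2/R$.

Two Gaussians with covariances at least $I/2$ are within total variation $C(\|m_1-m_2\|+\|S_1-S_2\|_F)$, by Pinsker's inequality. Apply this on the event $\|W\|^2\le5d$, and use convexity of total variation. The expectation in Part 3 is at most
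$$CAH\sqrt{d/R}+CA^2H^2(d/R)^{3/2}+o(1)\to0.\qquad∎$$

## 4. Sparse priors with prescribed cumulants

Sparse mixtures can imitate a change in the mean or variance of Gaussian noise. This idea appears in Cai and Jin [5] and in Kotekal and Gao [8]. We need a version for correlations and non-orthogonal designs.

For a finite measure $\Lambda$, let ${\rm CP}(\Lambda)$ be the law of the sum of the points of a Poisson process with intensity $\Lambda$. Its $l$th cumulant tensor is $\int x^{\otimes l}d\Lambda$. It is nonzero with probability at most the mass of $\Lambda$. For a random vector $U$ and a matrix $A$,
$$\|{\rm cum}_l(AU)\|_F\le\|A\|^l\,\|{\rm cum}_l(U)\|_F.\tag{10}$$

**Lemma 5.** *For $i=0,1$, let $U_i\in\mathbb R^N$ be the sum of a Gaussian vector with covariance at least $I/2$ and an independent ${\rm CP}(\Lambda_i)$ vector with bounded jumps. For every integer $J\ge2$,*
$${\rm TV}(U_0,U_1)\le C_J\Big(\sum_{l=1}^J\|{\rm cum}_l(U_1)-{\rm cum}_l(U_0)\|_F+\int\|x\|^{J+1}d(\Lambda_0+\Lambda_1)\Big),$$
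*where $C_J$ does not depend on $N$.*

*Proof.* Let $\varphi$ be the $N(0,I/2)$ density, and let the Gaussian part of $U_i$ be $N(m_i,S_i+I/2)$. The density of $U_i$ is $\mu_i^1*\varphi$, where $(\mu_i^t)$ is the convolution semigroup with generator
$$\mathcal L_i\varphi=-m_i\cdot\nabla\varphi+\tfrac12\langle S_i,\nabla^2\varphi\rangle+\int\big(\varphi(\cdot-x)-\varphi\big)\,d\Lambda_i(x).$$
Differentiating $\mu_1^t*\mu_0^{1-t}*\varphi$ in $t$ shows that the two densities differ in $L^1$ by at most $\|(\mathcal L_1-\mathcal L_0)\varphi\|_1$. By Taylor's formula,
$$(\mathcal L_1-\mathcal L_0)\varphi=\sum_{l=1}^J\frac{(-1)^l}{l!}\big\langle{\rm cum}_l(U_1)-{\rm cum}_l(U_0),\nabla^l\varphi\big\rangle+\text{remainder}.$$
For a symmetric tensor $T$, Cauchy–Schwarz and Hermite orthogonality give $\|\langle T,\nabla^l\varphi\rangle\|_1\le\sqrt{2^ll!}\,\|T\|_F$. This bounds the sum. With $T=x^{\otimes(J+1)}$, it also bounds the integral form of the remainder. ∎

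Below, "symmetric" means invariant under $x\mapsto-x$.

**Lemma 6.** *Fix $J\ge2$. For $0<t\le1$ and $\rho>0$ there are positive measures as follows. Each is supported in $[-J,J]$ or $[-J,J]^2$ and has mass at most $C\rho$, where $C=C(J)$.*

*(a) A symmetric measure $M_\rho$ on $\mathbb R$ of mass at most $Ct^2\rho$. For each $|c|\le t\rho$, a measure $M_{\rho,c}$ with first moment $c$ and with the same moments of orders $2,\dots,J$ as $M_\rho$.*

*(b) Symmetric measures $\Lambda^{\rm ax},\Lambda^{\rm gr},\Lambda$ on $\mathbb R^2$ such that $\Lambda^{\rm ax}$ is supported on $\{0\}\times\mathbb R$, the mass of $\Lambda^{\rm gr}$ is at most $Ct^2\rho$, and*
$$\int x_1^ix_2^j\,d(\Lambda-\Lambda^{\rm ax}-\Lambda^{\rm gr})=-t\rho\,\mathbf 1\{i=j=1\}\qquad(1\le i+j\le J).$$

*Proof.* The monomials of degree at most $J$ are linearly independent on $\mathcal G=\{-J,\dots,J\}$, and likewise on $\mathcal G^2$. So any prescribed moments of order at most $J$ and size $O(\epsilon)$ are realized by a signed measure on the grid with weights $O(\epsilon)$.

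(a) Take an atom of mass $|c|/t$ at $t\,{\rm sign}(c)$. Its first moment is $c$, and its higher moments are at most $t^2\rho$ in absolute value. Cancel those of orders $2,\dots,J$ with a signed grid measure whose first moment is zero. Then add $M_\rho$, defined to give weight $C't^2\rho$ to every grid point. For large $C'$ the sum is positive, and it is the required $M_{\rho,c}$.

(b) Choose an even signed measure $\varsigma$ on $\mathcal G$ with $\int z^ld\varsigma=\mathbf 1\{l=2\}$ for $1\le l\le J$. Let $\Lambda^{\rm ax}$ be the image of $\rho|\varsigma|$ under $z\mapsto(0,z)$. Let $\Lambda'$ be its image under
$$z\mapsto\big(-t\,z\,{\rm sign}\,\varsigma(\{z\}),\ z\big).$$
The $(i,j)$ moment of $\Lambda'-\Lambda^{\rm ax}$ is zero if $i=0$, is $-t\rho\,\mathbf 1\{j=1\}$ if $i=1$, and is $O(t^2\rho)$ if $i\ge2$. Cancel the last group by adding a symmetric signed grid measure to $\Lambda'$. Then add $\Lambda^{\rm gr}$, with weight $C't^2\rho$ at every point of $\mathcal G^2$. For large $C'$ the sum $\Lambda$ is positive. ∎

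## 5. The lower bound

We use the usual reduction to two priors, as in [4]. Suppose that:

- under $\Pi_0$, whp the parameter lies in $\Theta(k_1)$ and $\xi^\top\beta\le\theta/3$;
- under $\Pi_1$, whp it lies in $\Theta(k)$ and $\xi^\top\beta\ge2\theta/3$;
- the two marginal laws of $(X,y)$ are at total variation distance $o(1)$.

Condition each prior on its event. Under the first marginal law, a valid interval meets both half-lines with probability at least $1-2\alpha-o(1)$. Therefore
$$L(k_1,k;\xi)\ge(1-2\alpha-o(1))\,\theta/3.\tag{11}$$

### 5.1 The parametric term

We first show that, in all cases,
$$L(k_1,k;\xi)\ge n^{-1/2-o(1)}\|\xi\|_{(k^2\wedge n)}.\tag{12}$$
This is essentially known [17], and we include a short proof. Take $\Sigma=I$ and $\sigma=1$, with $\beta=0$ under $\Pi_0$. Fix a small $\eta>0$.

If $a=0$, let $\Pi_1$ put one coefficient of size $n^{-1/2-\eta}$ at the largest entry of $\xi$, with the same sign. This suffices because $\|\xi\|_{(k^2)}\le k\|\xi\|_\infty$.

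If $a>0$, let $T$ index the $\lfloor(k^2\wedge n)n^{-4\eta}\rfloor$ largest entries of $\xi$. Put $u=\xi_T/\|\xi_T\|$ and $\tau=n^{-1/2-2\eta}$. Under $\Pi_1$, draw independently
$$\beta_j=\tau\,{\rm sign}(u_j)\,{\rm Poisson}(n^\eta|u_j|).$$
Then $\mathbb E\|\beta\|_0\le kn^{-\eta}$ and $\mathbb E\|\beta\|^2\to0$. The variable $u^\top\beta$ has mean $n^\eta\tau$ and variance at most $n^\eta\tau^2$.

Whp $\|X_T\|\le3\sqrt n$. By (10), the $l$th cumulant of $X\beta$ given $X$ then has norm at most $n^\eta(3n^{-2\eta})^l\to0$. Lemma 5 with large $J$ shows that the marginal laws are at distance $o(1)$. So (11) applies with $\theta=n^{-1/2-\eta}\|\xi_T\|$. Letting $\eta\downarrow0$ gives (12).

This proves (1) when $a\le1/2$ or $\delta\le1$.

### 5.2 The main case

Let $1<\delta<\infty$, $a>1/2$ and $\|\xi\|=1$. Put $b=\max(a_1,1/2)$, so that $s=n^{b+o(1)}$. Fix
$$0<g<\min\Big\{\frac{a+b-1}2,\ \frac{b(1-\omega)}2\Big\},\qquad\theta=n^{-1/2+g}.$$
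To prove (1), it suffices to show that $L(k_1,k;\xi)\ge c\,\theta$ for a constant $c>0$.

The idea is as follows. An effect $\theta$ in the direction $\xi$ creates a covariance $\theta I$ between $y$ and $X\xi$. We hide it with sparse confounding of covariance $-\theta Kf(K)$. Proposition 4 supplies the factor $f(K)\approx K^{-1}$.

**Parameters.** Choose $\kappa'\in(1,\kappa)$ with $g<b(1-\omega')/2$. Choose $\eta>0$ so small that $g+4\eta<(a+b-1)/2$ and that
$$r_1=b/2-g-3\eta,\qquad r_2=g+\eta$$
are positive and satisfy (8). Fix an integer $J\ge2/\eta$. Put $d=p-1$ and
$$\tau=n^{-1/2-\eta},\qquad\rho=\frac{kn^{-\eta}}p,\qquad t=\sqrt{\frac sk},\qquad t'=\frac\theta{td\rho\tau^2},\qquad\rho_j=\frac{\theta(2|\xi_j|+p^{-1/2})}{t\tau}.$$
Then $t'=n^{g+3\eta-(a+b-1)/2+o(1)}\le1$. Consequently,
$$\Big(\sum_j\rho_j^2\Big)^{1/2}\le3d\rho\tau\le C\rho\sqrt p,\qquad\sum_j\rho_j\le Cp\rho.\tag{13}$$

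**The priors.** Draw $p$ independent pairs $Y_j$. Their law is ${\rm CP}(\Lambda)$ under $\Pi_1$ and ${\rm CP}(\Lambda^{\rm ax}+\Lambda^{\rm gr})$ under $\Pi_0$. Set
$$(\zeta_j,\tilde h_j)=(\tau Y_{j1},\ t'\tau Y_{j2}).$$
Let $h$ be the projection of $\tilde h$ onto $\xi^\perp$, replaced by $0$ if its norm exceeds $H=n^{-r_1-\eta}$. This replacement has probability $o(1)$, because
$$\mathbb E\|\tilde h\|^2\le Cp\rho(t'\tau)^2=n^{2g-b+3\eta+o(1)}=o(H^2).$$

Identify $\xi^\perp$ with $\mathbb R^d$. Run the construction of Section 3 there, with the $z_i$ independent of the $Y_j$, and put $\gamma=\gamma_h$. View $W$ as an $n\times p$ matrix with $W\xi=0$. With an independent $e\sim N(0,I_n)$, define
$$D=W\gamma+e,\qquad X=W+D\xi^\top.$$
Given the prior variables, the rows of $X$ are independent Gaussians with covariance
$$\Sigma=(I+\xi\gamma^\top)(\Omega^{-1}\oplus1)(I+\gamma\xi^\top).$$
Observing $X$ is equivalent to observing $(W,D)$. Also $X(\xi-\gamma)=e$.

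Let $\chi^0$ have independent coordinates $\tau\,{\rm CP}(M_{\rho_j})$, independent of everything else.

- Under $\Pi_0$, put $\beta=\zeta+\chi^0$ and $\sigma^2=1$. If $a_1<1/2$, omit both $\chi^0$ and $\Lambda^{\rm gr}$ from $\Pi_0$, so that $\beta=0$.
- Under $\Pi_1$, put $\beta=\zeta+\chi$ and $\sigma^2=1-\theta^2$. To define $\chi$, write $m_j=\theta(\xi_j-\gamma_j)/\tau$. Given $\gamma$, draw independently $\chi_j\sim\tau\,{\rm CP}(M_{\rho_j,m_j})$ if $|m_j|\le t\rho_j$, and set $\chi_j=\tau m_j+\chi_j^0$ otherwise.

Given $\gamma$, the vector $\chi$ has the same cumulants up to order $J$ as $\theta(\xi-\gamma)+\chi^0$.

**The covariance is admissible.** By Proposition 4, the spectrum of $\Sigma$ lies in $[1/\kappa'-o_P(1),\,1+o_P(1)]$. Replacing $(X,\beta)$ by $(c_0X,\beta/c_0)$, with $c_0=(\kappa'/\kappa)^{1/4}$, puts the spectrum in $[1/\kappa,1]$ whp. This changes only constants, so we suppress it.

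**The coefficients are sparse.** Under $\Pi_0$ with $a_1\ge1/2$, (13) gives
$$\mathbb E\|\beta\|_0\le Ct^2p\rho=Csn^{-\eta}=o(k_1).$$

Under $\Pi_1$, write $\gamma=ch+\gamma^\perp$ with $\gamma^\perp\perp h$, taking $c=0$ if $h=0$. By Proposition 4(2), the direction of $\gamma^\perp$ is conditionally uniform in a subspace of dimension at least $p-2$. Hence
$$\|\gamma^\perp\|_\infty=O_P\big(\|\gamma\|\sqrt{\log p/p}\big)=o_P(p^{-1/2}).$$
The coordinates of $\tilde h$ are i.i.d. and symmetric, so $\mathbb E[(\xi^\top\tilde h)^2/\|\tilde h\|^2;\ \tilde h\ne0]\le1/p$. Thus whp $|\xi^\top\tilde h|\le\|h\|$. Off the support of $\tilde h$ we then have
$$|ch_j|=|c\,\xi^\top\tilde h|\,|\xi_j|\le\|\gamma\|\,|\xi_j|.$$
So whp $|m_j|\le t\rho_j$ for every $j$ outside that support. With (13), this gives $\|\beta\|_0=O_P(p\rho)=o_P(k)$.

Under both priors, $\mathbb E\|\beta\|^2\le C(p\rho\tau^2+\theta^2)\to0$. So the norm constraint for $a=1$ holds whp.

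**The targets are separated.** Since $\gamma\perp\xi$, we have $\mathbb E[\xi^\top\chi\mid\gamma]=\theta$. The conditional variances of $\chi_j$ and $\chi_j^0$ are at most $Ct^2\rho_j\tau^2\le C\theta\tau$. Also $\xi^\top\zeta=O_P(\tau)$ and $\tau=o(\theta)$. Hence $\xi^\top\beta=i\theta+o_P(\theta)$ under $\Pi_i$, for $i=0,1$.

**The data are indistinguishable.** In Steps 1–3 we modify the two laws at a total variation cost of $o(1)$. In each use of Lemma 5, the jumps have norm $O_P(\tau\sqrt n)=O_P(n^{-\eta})$ and total intensity $O(n)$. The remainder term is therefore $o_P(1)$.

*Step 1: remove $\chi$.* Under $\Pi_1$, condition on $(X,\zeta,\gamma)$ and note that $\|X\|=O_P(\sqrt n)$. Lemma 5 lets us replace $\chi$ by $\theta(\xi-\gamma)+\chi^0$. This gives
$$y=X\zeta+X\chi^0+\theta e+\varepsilon .$$
If $a_1\ge1/2$, adding $X\chi^0$ is the same randomization of the data under both priors. It then suffices to compare the laws without it.

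If $a_1<1/2$, then $b=1/2$. By (10) and (13), each cumulant of $X\chi^0$ given $X$, up to order $J$, has norm
$$O_P(t^2\rho\sqrt p)=O_P(sn^{-\eta}/\sqrt p)=o_P(1).\tag{14}$$
Lemma 5 then removes $X\chi^0$.

*Step 2: replace $X\zeta$ by $W\zeta$.* Given everything except $\varepsilon$, this shifts the mean of $y$ by $D\,\xi^\top\zeta$. The shift has norm $O_P(\sqrt n\,\tau)=o_P(1)$. Under $\Pi_i$ we now observe $W$ and
$$\binom yD=\binom{W\zeta}{W\gamma}+N_i,\qquad N_i\sim N\left(0,\begin{pmatrix}I&i\theta I\\i\theta I&I\end{pmatrix}\right),$$
where $N_i$ is independent of $(W,\zeta,\tilde h,\gamma)$.

*Step 3: replace $W\gamma$.* For large $n$ the covariance of $N_i$ is at least $I/2$, so $N_i$ contains an independent summand $(0,e')$ with $e'\sim N(0,I/2)$. Apply Proposition 4(3) conditionally on $(\zeta,\tilde h)$. Since $Wh=W\tilde h$ whp, we may pass to
$$\binom yD=\binom{W\zeta}{f(K)W\tilde h}+N_i+\binom0{V(W)^{1/2}N'},\tag{15}$$
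with an independent standard Gaussian $N'$. The matrix $W$ has the same law under both priors and is independent of $(\zeta,\tilde h)$.

*Step 4: compare cumulants.* Condition on $W$ in the event of Proposition 4(1). Suppose first that $a_1\ge1/2$. By Lemma 6(b), the cumulants of (15) up to order $J$ agree under the two priors, except for the cross-covariance of $y$ and $D$. There the difference is
$$\theta I-tt'\rho\tau^2\,WW^\top f(K)=\theta\,(I-Kf(K)).$$
Its Frobenius norm is at most $\theta\sqrt n\,n^{-r_2}=n^{-\eta}$.

If $a_1<1/2$, omitting $\Lambda^{\rm gr}$ changes each cumulant by a further $O(t^2\rho\sqrt p)=o(1)$, by (10) and the computation in (14). In both cases Lemma 5 gives total variation $o(1)$.

Now (11) gives $L(k_1,k;\xi)\ge c\,\theta$, as required.

### 5.3 The case $p/n\to\infty$

Let $a>1/2$ and fix $\delta'>1$. Keep the $p'=\lceil\delta'n\rceil$ coordinates where $|\xi_j|$ is largest. Make the other covariates independent standard Gaussians with zero coefficients. The retained loading has norm at least $\|\xi\|_{(n)}$.

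Apply Section 5.2 to this submodel, with sparsities $k_1\wedge p'$ and $k\wedge p'$, which have the same exponents $a_1$ and $a$. This gives (1) with $\omega(\delta',\kappa)$ in place of $0$. Letting $\delta'\to\infty$ gives (1).

All arguments apply to an arbitrary sequence of loadings, so the bounds are uniform in $\xi$. This completes the proof of Theorem 1. ∎

## 6. What remains open

Theorem 1 identifies polynomial rates and does not determine logarithmic factors. In the cases they cover, [4], [12] and [17] are more precise. The adaptation benchmark is not determined here when (2) fails, that is, when both $k$ and $\sqrt p$ are polynomially larger than $k_1+\sqrt n$. Some such condition is needed: in part of that range, the lower bound of [4] for one coefficient exceeds (1).
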